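\documentclass[11pt]{amsart}
\usepackage{a4wide, amsmath, amssymb, mathrsfs, amsthm, enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sG}{\mathscr{G}}

\title{Euler equations for a hard-point gas with heavy particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

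\begin{document}

\begin{abstract}
We derive the non-linear compressible Euler equations, including the energy equation, from Newton's laws for a one-dimensional gas of elastically colliding particles with unequal masses. The density is fixed, space and time are scaled hyperbolically, and the initial state is a local Gibbs measure. We use no noise, no ergodic hypothesis and no velocity cutoff. Instead, the gas is required to contain a sparse family of very heavy particles, which may carry a vanishing fraction of the total mass. The limit holds, with a rate, as long as the Euler solution is smooth. It also holds for one fixed sequence of masses with finite mean, along a set of system sizes of logarithmic density one.
\end{abstract}

\maketitle

\section{Introduction}

The Euler equations of gas dynamics are expected to govern the large scale motion of any sufficiently non-integrable system of Newtonian particles. Morrey~\cite{Morrey} gave this part of Hilbert's sixth problem its usual form: start the particles in local equilibrium at a fixed density, rescale space and time by the same factor, and prove that the conserved quantities follow the Euler equations; see also~\cite{Spohn}. The standard approach needs ergodic properties of the infinite system which are out of reach. Existing derivations therefore add noise to the dynamics~\cite{OVY,EO}, let the gas become infinitely dilute~\cite{DHM}, or concern linear dynamics~\cite{BHO}. We know of no Newtonian system with short-range interaction for which the non-linear Euler equations with thermal pressure have been obtained in Morrey's scaling.

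This paper provides a class of such systems. We consider the hard-point gas, which consists of $N$ point particles on a ring, with masses $m_i>0$, velocities $v_i$ and gaps $r_i$ between the particles $i$ and $i+1$. The particles move freely, so that $\dot r_i=v_{i+1}-v_i$. When $r_i=0$, they collide elastically:
\begin{equation}\label{eq:dynamics}
 (v_i,v_{i+1})\mapsto(2\bar v-v_i,\,2\bar v-v_{i+1}),\qquad
 \bar v=\frac{m_iv_i+m_{i+1}v_{i+1}}{m_i+m_{i+1}} .
\end{equation}
In the Lagrangian variable $y=i/N\in\T=\R/\Z$ and the macroscopic time $s=t/N$, the expected limit is the Euler system of a one-dimensional ideal gas,
\begin{equation}\label{eq:euler}
 \partial_s\tau=\partial_yu,\qquad
 \bar m\,\partial_su=-\partial_yp,\qquad
 \partial_s\frac{\theta+\bar mu^2}{2}=-\partial_y(pu),\qquad p=\frac{\theta}{\tau}.
\end{equation}
Here $\tau$ is the length per particle, $u$ the velocity, $\theta$ the temperature and $\bar m$ the mean mass.

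Our first result is the derivation of~\eqref{eq:euler} from~\eqref{eq:dynamics}, together with the propagation of local equilibrium, whenever the gas contains a sparse family of heavy particles (Theorem~\ref{thm:main}). For example, take any periodic sequence of masses and add $\alpha\lfloor N^{2/3}\rfloor$ to every $\lfloor N^{2/3}\rfloor$-th one. For each $\alpha>0$, the empirical length, momentum and energy then follow any smooth solution of~\eqref{eq:euler} up to an error $O(N^{-1/3}\sqrt{\log N})$. Convergence persists if $\alpha\to0$ and $\alpha\log N\to\infty$. In that case the heavy particles leave no trace in the limit equations, just like the weak noise in~\cite{OVY}, but the dynamics remains Hamiltonian.

Our second result is that the masses need not depend on $N$. We exhibit one sequence $(m_i)_{i\ge1}$ with finite mean such that the gas formed by its first $N$ terms has the hydrodynamic limit~\eqref{eq:euler}, as $N\to\infty$ along a set of logarithmic density one (Corollary~\ref{cor:fixed}).

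Both results rest on a bound for the heat which passes through a heavy particle (Proposition~\ref{prop:heat}). We follow Yau's relative entropy method~\cite{Yau}, in a pathwise form. In that method, ergodicity serves to remove the terms which are linear in the deviation from local equilibrium. For the momentum flux of the hard-point gas, the virial identity does this. The energy flux is only needed at the heavy particles, where it is essentially the area enclosed by the two cumulative forces acting from the left and from the right. Since these forces are monotone in time, a stopping argument on dyadic intervals bounds the area by a quantity which is quadratic in the deviation from equilibrium. The cubic energy current, which forces a modification of the kinetic energy in~\cite{OVY}, never appears.

The heavy particles are essential to the argument. We do not treat uniformly bounded masses, such as two fixed alternating ones, and that case remains open.

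\medskip

\noindent\textbf{Organization of the paper:} Section~\ref{sec:model} reviews earlier work and sets up the model. Section~\ref{sec:static} contains the estimates in local equilibrium, and Section~\ref{sec:heat} the bound on the heat flux. The hydrodynamic limit is proved in Section~\ref{sec:limit}.

\section{Hard-point gas}\label{sec:model}

We first place the problem in the literature. Then we state the assumption on the masses and fix the notation for the proofs.

\subsection{Background}

Olla, Varadhan and Yau~\cite{OVY} derived the Euler equations in the smooth regime for Hamiltonian systems with bounded velocities and a weak conservative noise. Anharmonic chains with such a noise were treated in~\cite{EO}. Deng, Hani and Ma~\cite{DHM} reached the Euler equations from deterministic hard spheres through the Boltzmann equation. In their limit the volume fraction vanishes and the number of collisions per particle diverges very slowly. Oelschl\"ager~\cite{Oel} obtained an Euler system at zero temperature for a moderate interaction, whose range is much larger than the distance between particles.

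At fixed density and without noise, the hydrodynamic limit is known for hard rods of equal mass~\cite{BDS}. That system is integrable, and its limit is a kinetic equation instead of~\eqref{eq:euler}. The work closest to ours is that of Bernardin, Huveneers and Olla~\cite{BHO} on a harmonic chain with random masses. They obtained linear Euler equations by showing that Anderson localization freezes the thermal energy. The idea that suppressing heat transport can replace ergodicity comes from their paper.

For the hard-point gas with unequal masses, the system~\eqref{eq:euler} is supported by simulations~\cite{MS,CGKD}. A heavy particle in such a gas is known as an adiabatic piston. Averaging results for finitely many particles can be found in~\cite{NS,Wright}, and a single piston in a large ideal gas was studied in~\cite{CLS}, up to two collisions per gas particle. Here the number of pistons and the number of collisions per particle both diverge, and the gas between the pistons need not be integrable.

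\subsection{Hard-point gas with heavy particles}

Indices are taken modulo $N$, and $Z(t)=(r_i(t),v_i(t))_{i=1}^N$ denotes the state at time $t$. We also use positions $q_i$, $i\in\Z$, with $q_{i+1}-q_i=r_i$ and $\dot q_i=v_i$. In the coordinates $\sqrt{m_i}\,q_i$, the dynamics at fixed total length is a billiard in a polyhedron. Hence, for almost every initial state, only binary collisions occur, one at a time and finitely many in each bounded time interval. Moreover, the flow preserves the Lebesgue measure on $(0,\infty)^N\times\R^N$; see \cite[Chapter~6]{CFS}. Trajectories are taken right-continuous.

A collision transfers a momentum $J\ge0$ and the energy $J\bar v$ from the left particle to the right one. By~\eqref{eq:dynamics}, $\bar v$ is the average of the velocities of either particle before and after the collision.

The masses may depend on $N$ and are subject to the following condition.

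\begin{assumption}\label{ass}
There are constants $C_0,\kappa,\bar m>0$ and, for each $N$ in an infinite set of integers, indices $1\le i_1<\dots<i_K\le N$ and numbers $\ell\ge1$, $\bar m_N>0$ such that
\[
 K\le N^{1/2-\kappa},\qquad \ell=o(\log K),\qquad \bar m_N\to\bar m\qquad\text{as }N\to\infty .
\]
With $n:=N/K$, $i_{K+1}:=i_1+N$ and $n_k:=i_{k+1}-i_k$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item For all $k$ we have $n/C_0\le n_k\le C_0n$ and $M_k:=m_{i_k}\ge n/\ell$.
\item For all $k$ and $1\le l<n_k$ we have $\sum_{j=1}^l m_{i_k+j}\le C_0l$ and $\sum_{j=1}^l m_{i_{k+1}-j}\le C_0l$.
\item For $1\le l\le N$ we have $|\sum_{i=1}^l(m_i-\bar m_N)|\le C_0n$.
\end{enumerate}
\end{assumption}

The particles $i_k$ are called \emph{heavy}. Note that $K\to\infty$. We fix a smooth solution $(\tau,u,\theta)$ of~\eqref{eq:euler} on $[0,T]\times\T$ with $\tau,\theta>0$. The \emph{local Gibbs measure} $\sG_s$ is the product measure under which $r_i$ is exponential with mean $\tau(s,i/N)$ and $v_i$ is Gaussian with mean $u(s,i/N)$ and variance $\theta(s,i/N)/m_i$.

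The system~\eqref{eq:euler} is symmetrizable hyperbolic, and we use the following standard consequence of the well-posedness theory in \cite{Kato} and \cite[Chapter~2]{Majda}. For large $N$, the system with $\bar m_N$ in place of $\bar m$ has a smooth solution $(\tau^N,u^N,\theta^N)$ on $[0,T]$ with the same initial data. These solutions are uniformly bounded in $C^3$ and lie within $O(|\bar m_N-\bar m|)$ of $(\tau,u,\theta)$ in the supremum norm. Indeed, rescaling $u$ and $s$ turns a change of $\bar m$ into a change of the initial data.

From now on Assumption~\ref{ass} is in force and $N$ is large. The constants $c,C>0$ and those implied by $\lesssim$ depend only on $C_0,\kappa,\bar m,T$ and the Euler solution. We set
\[
 \eps:=\frac1K=\frac nN,\qquad H:=K\log N+\frac N{K^2}\ge N^{1/3}.
\]

\subsection{Cells and basic definitions}

The $k$-th \emph{cell} is $I_k:=\{i_k,\dots,i_{k+1}-1\}$, with $k$ taken modulo $K$. For $t\in[0,NT]$, let $(\tau_k,u_k,\theta_k)(t)$ be the value of $(\tau^N,u^N,\theta^N)$ at $(t/N,i_k/N)$, and let $p_k:=\theta_k/\tau_k$. We write $\Delta u_k:=u_{k+1}-u_k$, and similarly for $p_k$. Such differences are $O(\eps)$, and each time derivative gains a factor $1/N$. The Euler equations and Taylor's formula give
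\begin{equation}\label{eq:consistency}
 \frac{\dot\theta_k}{\theta_k}=-2\frac{\dot\tau_k}{\tau_k},\qquad
 \frac{\dot p_k}{p_k}=-3\frac{\dot\tau_k}{\tau_k},\qquad
 |e_k|+|\Delta p_k+\bar m_Nn_k\dot u_k|\lesssim\eps^2,
\end{equation}
where $e_k:=n_k\dot\tau_k-\Delta u_k$.

Let $L_k:=q_{i_{k+1}}-q_{i_k}$ be the length of the cell. For $i\in I_k$ put $c_i:=v_i-u_k$ and $\sigma_i:=(q_i-q_{i_k})/L_k\in[0,1]$. The deviation of the cell from equilibrium is described by
\begin{align*}
 \delta_k&:=c_{i_k},&
 \Lambda_k&:=L_k-n_k\tau_k,&
 \Theta_k&:=\frac12\sum_{i\in I_k}(m_ic_i^2-\theta_k),\\
 P_k&:=\sum_{i\in I_k}m_ic_i,&
 \Gamma_k&:=\sum_{i\in I_k}m_ic_i\sigma_i,&
 Y_k&:=\sum_{i\in I_k}m_i\sum_{j=i}^{i_{k+1}-1}(r_j-\tau_k).
\end{align*}
We also need the constants $\mu_k:=\sum_{i\in I_k}m_i$ and $\nu_k:=n_k^{-1}\sum_{i\in I_k}m_i(i_{k+1}-i)$. By Assumption~\ref{ass}, $M_k\le\nu_k\le\mu_k\lesssim n$.

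Let $\psi_t$ be the density of the local Gibbs measure whose parameters in the cell $I_k$ are $(\tau_k,u_k,\theta_k)(t)$. We use the same symbol for the measure. Since $\tau_k^2\theta_k$ is constant in time,
\[
 \psi_t=\mathrm{const}\cdot\exp\Big(-\sum_k\frac{\cE_k}{\theta_k}\Big),\qquad \cE_k:=\Theta_k+p_k\Lambda_k,
\]
with a constant which does not depend on $t$. Our main object is the log-likelihood ratio
\[
 \cH(t):=\log\frac{\psi_0(Z(0))}{\psi_t(Z(t))}
 =\sum_k\frac{\cE_k}{\theta_k}(t)-\sum_k\frac{\cE_k}{\theta_k}(0).
\]
We write $\P_0$ and $\E_0$ when $Z(0)$ has law $\psi_0$. By the invariance of the Lebesgue measure,
\begin{equation}\label{eq:liouville}
 \E_0\big(e^{-\cH(t)}F(Z(t))\big)=\int F\dd\psi_t\qquad\text{for all measurable }F\ge0 .
\end{equation}

\section{Estimates in local equilibrium}\label{sec:static}

In this section we construct a functional $S_t$ which measures the distance of a configuration from local equilibrium, and we bound its exponential moment. Besides the cell variables, it has to see the gas next to each heavy particle on all scales.

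Each cell $I_k$ has two \emph{layers}. Both consist of the particles of $I_k\setminus\{i_k\}$. In the first layer, $z_i:=q_i-q_{i_k}$ is the distance to the heavy particle $i_k$. In the second, $z_i:=q_{i_{k+1}}-q_i$ is the distance to $i_{k+1}$. Let $\eta:=2\cdot\one_{(1/2,1]}$ and $\varphi(z):=\int_z^\infty\eta$. For a layer and $w\ge1$ we define
\begin{align*}
 D_w&:=\sum_i\Big(1+\frac{m_ic_i^2}{\theta_k}\Big)\one_{\{z_i\le w\}},&
 \Pi_w&:=\sum_im_ic_i^2\,\eta(z_i/w)-p_kw,\\
 G_w&:=\sum_im_ic_i\,\varphi(z_i/w),&
 \tilde G_w&:=\sum_im_ic_i\,\eta(z_i/w).
\end{align*}
Assumption~\ref{ass}(ii) implies
\begin{equation}\label{eq:massD}
 \sum_{i:\,z_i\le w}m_i(1+c_i^2)\lesssim D_w .
\end{equation}

Under $\psi_t$, the $z_i$ are the first $n_k-1$ points of a Poisson process of intensity $1/\tau_k$, and the marks $\xi_i:=(m_i/\theta_k)^{1/2}c_i$ are independent standard Gaussians. Hence $\int e^{D_w/4}\dd\psi_t\le e^{Cw}$, and we can fix $C_1$ such that
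\begin{equation}\label{eq:C1}
 \psi_t(D_w>C_1w)\le e^{-w}\qquad\text{for all }w\ge1 .
\end{equation}
Next, we fix a constant $c_1\in(0,1]$ so small that $C_1c_1n<n_k-1$ and $\sqrt{c_1}\,n<n_k\tau_k/4$ for all $k$ and $t$. Let $W$ be the largest power of two with $W\le c_1n/\ell$. Then $W\le M_k$ and $n/W\lesssim\ell$. From now on $w$ ranges over $\{1,2,4,\dots,W\}$.

\begin{definition}
For a layer, let $\lambda$ be the largest $w$ with $D_w>C_1w$, and let $\lambda:=0$ if there is none. Its cost is
\[
 S^{\mathrm{layer}}:=\lambda+D_1+\sum_{w>\lambda}\frac{G_w^2+\tilde G_w^2+\Pi_w^2}{w}.
\]
The cost $S^k$ of the $k$-th cell is the sum of the costs of its two layers and of
\[
 M_k\delta_k^2+\sum_{X\in\{\Lambda_k,\Theta_k,P_k,\Gamma_k,Y_k/n\}}\min(X^2/n,\,n).
\]
We set $S_t:=\sum_kS^k$, with the parameters taken at time $t$. Along a trajectory, $S_t$ is evaluated at $Z(t)$, and the time $t$ is called \emph{regular} if $S_t\le W/2$.
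\end{definition}

At a regular time, every layer has $\lambda\le W/2$, and
\begin{equation}\label{eq:regular}
 |\Lambda_k|,|\Theta_k|,|P_k|,|\Gamma_k|,\frac{|Y_k|}n\le\sqrt{nS^k},\qquad
 |\delta_k|\le\sqrt{\frac{\ell S^k}{n}}\le1,\qquad L_k\ge\frac{n_k\tau_k}2 .
\end{equation}

\begin{lemma}\label{lem:static}
There is a constant $c_2>0$ such that $\int e^{c_2S_t}\dd\psi_t\le N^{CK}$ for all $t\in[0,NT]$.
\end{lemma}

\begin{proof}
In this proof $\E$ refers to $\psi_t$. The cost $S^k$ depends only on $(r_i,v_i)_{i\in I_k}$, so the $S^k$ are independent. By H\"older's inequality it suffices to bound, for each of the finitely many parts of $S^k$, an exponential moment by $N^C$.

We use Bernstein's bound in the following form. Suppose that $\log\E e^{xX}\le Cbx^2$ for $|x|\le1/C$. Then $|X|>y$ has probability at most $2\exp(-c\min(y^2/b,y))$, and therefore
\begin{equation}\label{eq:bernstein}
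 \E\exp\big(c\min(X^2/b,\,b)\big)\le C
\end{equation}
for a smaller $c$. This applies with $b=n$ to $\Lambda_k$, $\Theta_k$ and $Y_k/n$, which are sums of $n_k$ independent, centred, uniformly subexponential variables. It also applies to $P_k$ and $\Gamma_k$, which, given the gaps, are centred Gaussians of variance at most $\theta_k\mu_k$. The term $M_k\delta_k^2$ is $\theta_k$ times the square of a standard Gaussian.

Now consider a layer. We have seen that $D_1$ has a bounded exponential moment, and so has $\lambda$ by~\eqref{eq:C1}. Let $\Pi_w^\infty$ be defined like $\Pi_w$, but with the whole marked Poisson process. If $\lambda<W$, then fewer than $n_k-1$ points lie in $[0,W]$, so that $\Pi_w=\Pi_w^\infty$. Also $|\Pi_w|\lesssim w$ for $w>\lambda$. Thus
\[
 \sum_{w>\lambda}\Pi_w^2/w\lesssim\sum_w\min\big((\Pi_w^\infty)^2/w,\,w\big).
\]
The $\Pi_w^\infty$ are centred compound Poisson variables. They are independent, since the intervals $(w/2,w]$ are disjoint. Each satisfies~\eqref{eq:bernstein} with $b=w$, and there are $O(\log N)$ of them.

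Finally, condition on the gaps, and consider those $w$ for which $[0,w]$ contains at most $C_1w$ points. They include all $w>\lambda$. Over these scales, $(G_w/\sqrt w)_w$ is a centred Gaussian vector. By Assumption~\ref{ass}(ii), its covariances are at most $C\min(w,w')/\sqrt{ww'}$, so its covariance matrix has bounded operator norm. Its dimension is $O(\log N)$. Hence its squared length has an exponential moment bounded by $N^C$. The same argument applies to $\tilde G_w$.
\end{proof}

The next lemma lets us pass between $\psi_{Ns}$ and $\sG_s$.

\begin{lemma}\label{lem:renyi}
Let $\sG$ and $\sG'$ be local Gibbs measures whose parameters $\tau$ and $\theta$ lie in a fixed compact subset of $(0,\infty)$. Suppose that, for each particle, their parameters differ by at most a sufficiently small $\zeta$. Then $\sG(A)\le e^{CN\zeta^2}\sG'(A)^{1/2}$ for every Borel set $A$.
\end{lemma}

\begin{proof}
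The integral $\int(\mathrm d\sG/\mathrm d\sG')^2\dd\sG'$ factorizes. A gap contributes $(1-(\tau/\tau'-1)^2)^{-1}$, and a velocity contributes
\[
 \big(1-(\theta/\theta'-1)^2\big)^{-1/2}\exp\Big(\frac{m_i(u-u')^2}{2\theta'-\theta}\Big).
\]
As $\sum_im_i\lesssim N$, the product is at most $e^{CN\zeta^2}$. The Cauchy--Schwarz inequality gives the claim.
\end{proof}

\section{Heat flux through the heavy particles}\label{sec:heat}

This section is deterministic. Fix $C_2$ so large that
\begin{equation}\label{eq:energy}
 \sum_{i=1}^N(r_i+m_iv_i^2)\le C_2N
\end{equation}
has $\psi_0$-probability at least $1-e^{-N}$. The left-hand side is conserved. A trajectory is called \emph{admissible} on $[0,t]\subset[0,NT]$ if it satisfies~\eqref{eq:energy} and $L_k\ge n_k\tau_k/4$ on $[0,t]$ for all $k$. In that case $L_k>W$, and we have the crude bounds
\begin{equation}\label{eq:crude}
 |\Lambda_k|,|\Theta_k|,|P_k|,|\Gamma_k|,|Y_k|/n\lesssim N,\qquad
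 |v_{i_k}|,|\delta_k|\lesssim\sqrt{K\ell}\le\sqrt N .
\end{equation}

Let $A_k^-(t)$ be the momentum which the heavy particle $i_k$ has received from its left neighbour up to time $t$. Let $A_k^+(t)$ be the momentum which it has given to its right neighbour. Both are non-decreasing. We put
\[
 x_k^-(t):=A_k^-(t)-\int_0^tp_k,\qquad x_k^+(t):=A_k^+(t)-\int_0^tp_k+M_ku_k(t),
\]
so that $M_k\dd\delta_k=\mathrm dx_k^--\mathrm dx_k^+$. For a function $f$ of time we write $\hat f(t):=(f(t-)+f(t))/2$. The \emph{heat} passed to the $k$-th cell is
\[
 Q_k(t):=\int_{(0,t]}\hat\delta_k\dd x_k^- .
\]

We first express $x_k^\pm$ through the two layers adjacent to the particle $i_k$. The sign $+$ refers to the first layer of $I_k$, and the sign $-$ to the second layer of $I_{k-1}$. Let $\chi(x):=\sqrt{1+x^2}-1$, a convex function comparable to $\min(x^2,|x|)$.

\begin{lemma}\label{lem:layer}
Along an admissible trajectory, for each $k$, each sign and each scale $w$,
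\begin{equation}\label{eq:layer}
 \mathrm dx_k^\pm=\pm\,\mathrm dG_w+\pi_w\dd t
\end{equation}
with functions $\pi_w$ which satisfy $\sum_ww|\pi_w|\lesssim N^{3/2}$. At regular times we also have $|G_W|\lesssim W$, $|\pi_W|\lesssim1$ and
\begin{equation}\label{eq:layersum}
 \sum_w\Big(w\chi(\pi_w)+\min(G_w^2/w,\,w)\Big)\lesssim S^{\mathrm{layer}}+n\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
A collision within the layer does not change $G_w$, since both particles have the same $z_i$. A collision with the heavy particle at the far end does not change it either, since the cell is longer than $W$. In the layer to the right of $i_k$ we have $\dot z_i=c_i-\delta_k$, and so
\[
 \mathrm dG_w=\mathrm dA_k^+-\Big(p_k+\frac{\Pi_w-\delta_k\tilde G_w}{w}+\dot u_k\sum_im_i\varphi(z_i/w)\Big)\dd t .
\]
In the layer to the left we have $\dot z_i=\delta_k+\Delta u_{k-1}-c_i$, and so
\[
 \mathrm dG_w=-\mathrm dA_k^-+\Big(p_{k-1}+\frac{\Pi_w-(\delta_k+\Delta u_{k-1})\tilde G_w}{w}-\dot u_{k-1}\sum_im_i\varphi(z_i/w)\Big)\dd t .
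\]
As $|\Delta p_k|+\mu_k|\dot u_k|\lesssim\eps$ for all $k$, this proves~\eqref{eq:layer} with
\begin{equation}\label{eq:pi}
 w|\pi_w|\lesssim|\Pi_w|+(1+|\delta_k|)|\tilde G_w|+\eps w .
\end{equation}
The intervals $(w/2,w]$ are disjoint. Hence \eqref{eq:energy} and~\eqref{eq:crude} give $\sum_ww|\pi_w|\lesssim N^{3/2}$.

Consider a regular time. Then $|\delta_k|\le1$ and $D_W\le C_1W$, and the bounds on $G_W$ and $\pi_W$ follow from~\eqref{eq:massD}. For $w>\lambda$ we use $\chi(x)\le x^2$, \eqref{eq:pi} and $\sum_ww\le2n$. These scales contribute at most a multiple of $S^{\mathrm{layer}}+n\eps^2$ to~\eqref{eq:layersum}. For $w\le\lambda$ we use $\chi(x)\le|x|$. By~\eqref{eq:massD}, these scales contribute at most a multiple of
\[
 \sum_{w\le\lambda}\big(|\Pi_w|+|\tilde G_w|+w\big)\lesssim\lambda+D_{2\lambda}\lesssim\lambda .
\]
The last step uses $2\lambda\le W$ and the maximality of $\lambda$.
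\end{proof}

The following lemma combines the dyadic expansion of a Stieltjes integral, in the spirit of Young~\cite{Young}, with a Calder\'on--Zygmund stopping rule~\cite{CZ}. For $I=(t',t'']$ we write $f[I]:=f(t'')-f(t')$.

\begin{lemma}\label{lem:area}
Let $\rho\ge1$, and let $x^\pm$ be right-continuous functions such that $x^\pm(t)+\rho t$ are non-decreasing. Put $x:=x^--x^+$ and
\[
 d(I):=|x^-[I]|+|x^+[I]|,\qquad \mathcal A(I):=\int_I\big(\hat x-x(\inf I)\big)\dd x^- .
\]
Let $J$ be an interval of length $W$ with $d(J)\le\rho W$. Then
\[
 |\mathcal A(J)|\le C\rho^2\Big(W+\sum_I\min(d(I),|I|)^2\Big),
\]
where $I$ runs over the dyadic subintervals of $J$ of length at least one, including $J$.
\end{lemma}

\begin{proof}
The total variations of $x^-$ and $x^+$ on $I$ add up to at most $d(I)+4\rho|I|$. Thus $|\mathcal A(I)|\le(d(I)+4\rho|I|)^2$. If $I'$ and $I''$ are the left and right halves of $I$, then
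\begin{equation}\label{eq:chen}
 \mathcal A(I)=\mathcal A(I')+\mathcal A(I'')+x[I']\,x^-[I''] .
\end{equation}
Starting from $J$, we bisect an interval $I$ whenever $|I|>1$ and $d(I)\le\rho|I|$. By the variation bound for its parent, every interval produced in this way has $d(I)\le10\rho|I|$, and hence $d(I)\le10\rho\min(d(I),|I|)$. This controls all the product terms in~\eqref{eq:chen}.

An interval which is not bisected has $|\mathcal A(I)|\le(14\rho)^2|I|^2$. Either it has length one, and there are at most $W$ such intervals, or $d(I)>|I|$, in which case $|I|=\min(d(I),|I|)$. Adding up proves the lemma.
\end{proof}

\begin{proposition}\label{prop:heat}
Let the trajectory be admissible on $[0,t]$. Then $\sum_k|Q_k(t)|\lesssim N^4$. Suppose in addition that $t$, all integers in $[0,t]$, and all times in $[0,t]$ outside a set $\cB$ of measure at most $N^{-5}$ are regular. Then
\[
 \sum_k|Q_k(t)|\lesssim S_0+S_t+H+\frac1W\bigg(\sum_{j\in\Z\cap(0,t)}(S_j+H)+\int_{[0,t]\setminus\cB}(S_{t'}+H)\dd t'\bigg).
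\]
\end{proposition}

\begin{proof}
Identity~\eqref{eq:layer} with $w=1$ gives $A_k^-(t)\lesssim N^{5/2}$. The first claim follows from this and~\eqref{eq:crude}.

For the second claim, fix $k$ and extend $x_k^\pm$ by constants outside $[0,t]$. For a shift $a\in\{0,\dots,W-1\}$, cover $(0,t]$ by at most $t/W+2$ intervals $J$ of length $W$ with endpoints in $a+W\Z$. Lemma~\ref{lem:layer} with $w=W$ gives $d(J)\lesssim W$. Since the $A_k^\pm$ are non-decreasing, Lemma~\ref{lem:area} applies with a constant $\rho$. With $t_J:=\max(\inf J,0)$, the heat passed during $J\cap(0,t]$ is
\[
 \delta_k(t_J)\,x_k^-[J]+\frac{\mathcal A(J)}{M_k}.
\]
The first term is at most $W\delta_k(t_J)^2+d(J)^2/W$ in absolute value. Using $W\le M_k$, we obtain
\begin{equation}\label{eq:Q1}
 |Q_k(t)|\lesssim\sum_J\big(S^k(t_J)+1\big)+\frac1W\sum_w\sum_{|I|=w}\min(d(I),w)^2,
\end{equation}
where the intervals $I$ of length $w$ have their endpoints in $a+w\Z$.

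Suppose that $I\cap(0,t]=(t',t'']$. By~\eqref{eq:layer}, the bound $\min(x^2,1)\lesssim\chi(x)$ and Jensen's inequality,
\[
 \min(d(I),w)^2\lesssim w\sum_\pm\bigg(\min\Big(\frac{G_w(t')^2}w,w\Big)+\min\Big(\frac{G_w(t'')^2}w,w\Big)+\int_{t'}^{t''}\chi(\pi_w)\bigg).
\]
We insert this into~\eqref{eq:Q1} and average over $a$. An integer in $(0,t)$ belongs to $a+w\Z$ for a fraction $1/w$ of the shifts, which cancels the factor $w$ in the endpoint terms. At the endpoints $0$ and $t$ we use $w\le W$ instead. The sum over the scales can now be taken at each fixed time, by means of~\eqref{eq:layersum}. The set $\cB$ contributes $O(N^{-5}N^{3/2})$. With $U^k:=S^{k-1}+S^k+1+n\eps^2$ we arrive at
\[
 |Q_k(t)|\lesssim U^k(0)+U^k(t)+\frac1W\bigg(\sum_{j\in\Z\cap(0,t)}U^k(j)+\int_{[0,t]\setminus\cB}U^k\bigg).
\]
It remains to sum over $k$ and to note that $K(1+n\eps^2)\le H$.
\end{proof}

\section{Hydrodynamic limit of the particle system}\label{sec:limit}

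We now estimate the log-likelihood ratio $\cH$. The first step is to show that, apart from the heat flux, its increments are quadratic in the deviation from local equilibrium, up to small errors.

\begin{proposition}\label{prop:balance}
Along an admissible trajectory,
\begin{equation}\label{eq:balance}
 \mathrm d\cH=\sum_k\Big(\frac1{\theta_k}-\frac1{\theta_{k-1}}\Big)\dd Q_k+\mathrm d\mathcal C+\mathcal R\dd t ,
\end{equation}
where $|\mathcal R|\lesssim N^2$. At regular times,
\[
 |\mathcal C|\lesssim\sqrt{HS_t}\qquad\text{and}\qquad|\mathcal R|\lesssim\frac{\ell S_t+H}{N}.
\]
\end{proposition}

\begin{proof}
\textit{Step 1.} We derive the balance law of one cell, and omit the index $k$ where no confusion can arise. The cell exchanges energy with its neighbours only through the collisions counted by $A_k^-$ and $A_{k+1}^-$. Since $\dot L=\delta_{k+1}-\delta_k+\Delta u$ and $\dot\theta=-2p\dot\tau$,
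\begin{align}
 \mathrm d\cE&=\hat\delta_k(\mathrm dA_k^--p\dd t)-(\hat\delta_{k+1}+\Delta u)(\mathrm dA_{k+1}^--p\dd t)+(\dot p\Lambda-\dot uP)\dd t\notag\\
 &=\mathrm dQ_k-\mathrm dQ_{k+1}-\Delta u\,(\mathrm dA_{k+1}^--p\dd t)+(\dot p\Lambda-\dot uP-\Delta p\,\delta_{k+1})\dd t.\label{eq:dE}
\end{align}

The force in the third term is eliminated by the virial identity. We have
\[
 \dot\sigma_i=\frac{c_i-\delta_k-\sigma_i\dot L}{L},\qquad
 \sum_{i\in I_k}m_ic_i^2=pL+2\Theta-p\Lambda,\qquad
 \sum_{i\in I_k}m_i\sigma_i=\mu-\nu+\frac{\nu\Lambda-Y}{L}.
\]
The quantity $\Gamma$ jumps only at collisions with the particle $i_{k+1}$, where $\sigma_i=1$. Therefore
\begin{equation}\label{eq:virial}
 \mathrm dA_{k+1}^--p\dd t=-\mathrm d\Gamma+\bigg(\frac{2\Theta-p\Lambda-\delta_kP-\dot L\Gamma-\dot u(\nu\Lambda-Y)}{L}-\dot u(\mu-\nu)\bigg)\dd t .
\end{equation}
The momentum $P$ in~\eqref{eq:dE} is eliminated by
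\begin{equation}\label{eq:Y}
 \dot Y=\mu(\delta_{k+1}+\Delta u)-P-\nu n_k\dot\tau .
\end{equation}
By~\eqref{eq:consistency}, we also have $\dot p\Lambda-(\dot\theta/\theta)\cE=(\dot\tau/\tau)(2\Theta-p\Lambda)$ and $\dot\tau/\tau-\Delta u/L=(\dot\tau\Lambda/\tau+e)/L$. Inserting \eqref{eq:virial} and~\eqref{eq:Y} into~\eqref{eq:dE}, we find
\begin{equation}\label{eq:cell}
 \theta\dd\Big(\frac{\cE}{\theta}\Big)=\mathrm dQ_k-\mathrm dQ_{k+1}+\Delta u\dd\Gamma+\dot u\dd Y-\dot u(\mu-\bar m_Nn_k)\delta_{k+1}\dd t+R_k\dd t,
\end{equation}
where
\begin{align*}
 R_k:={}&\frac{\dot\tau\Lambda/\tau+e}{L}(2\Theta-p\Lambda)+\frac{\Delta u}{L}\big(\delta_kP+\dot L\Gamma+\dot u(\nu\Lambda-Y)\big)\\
 &+\dot u\nu e-(\Delta p+\bar m_Nn_k\dot u)\delta_{k+1}.
\end{align*}

\textit{Step 2.} We treat the fluctuations of the cell masses. Put
\[
 f_k:=\frac{\dot u_k(\mu_k-\bar m_Nn_k)}{\theta_k},\qquad
 \bar f:=\frac1K\sum_kf_k,\qquad F_k:=\sum_{1\le j<k}(f_j-\bar f).
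\]
Summation by parts and Assumption~\ref{ass}(iii) give $|\bar f|\lesssim\eps^2$, $|F_k|\lesssim\eps$ and $|\dot F_k|\lesssim\eps/N$. As $F_{K+1}=F_1=0$ and $\delta_{k+1}-\delta_k=\dot\Lambda_k+e_k$,
\[
 -\sum_kf_k\delta_{k+1}=-\bar f\sum_k\delta_k+\sum_kF_k(\dot\Lambda_k+e_k).
\]
Dividing~\eqref{eq:cell} by $\theta_k$ and summing over $k$, we obtain~\eqref{eq:balance} with
\begin{align*}
 \mathcal C&:=\sum_k\Big(\frac{\Delta u_k\Gamma_k+\dot u_kY_k}{\theta_k}+F_k\Lambda_k\Big),\\
 \mathcal R&:=\sum_k\Big(\frac{R_k}{\theta_k}-\bar f\delta_k+F_ke_k-\Gamma_k\frac{\mathrm d}{\mathrm dt}\frac{\Delta u_k}{\theta_k}-Y_k\frac{\mathrm d}{\mathrm dt}\frac{\dot u_k}{\theta_k}-\dot F_k\Lambda_k\Big).
\end{align*}

\textit{Step 3.} Let $X_k$ be the largest of $|\Lambda_k|,|\Theta_k|,|P_k|,|\Gamma_k|,|Y_k|/n$. Using $L_k\gtrsim n$, \eqref{eq:consistency} and $\eps=n/N$, we get $|\mathcal C|\lesssim\eps\sum_kX_k$ and
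\[
 |\mathcal R|\lesssim\frac1N\sum_k\Big(\frac{X_k^2}{n}+(|\delta_k|+|\delta_{k+1}|+\eps)(X_k+n\eps)\Big)
 \lesssim\frac1N\sum_k\Big(\frac{X_k^2}n+n\delta_k^2+n\eps^2\Big).
\]
The claims now follow from \eqref{eq:crude}, \eqref{eq:regular}, the Cauchy--Schwarz inequality and $N\eps^2\le H$.
\end{proof}

Next we close the estimate by a stopping argument.

\begin{proposition}\label{prop:likelihood}
For all sufficiently large constants $\beta$ and $\gamma$, and all large $N$,
\[
 \P_0\big(\cH(t)\le\beta He^{\gamma\ell t/N}\text{ for all }t\in[0,NT]\big)\ge1-e^{-\beta H/2}.
\]
\end{proposition}

\begin{proof}
Put $h(t):=\beta He^{\gamma\ell t/N}$. The constants implied by $\lesssim$ below do not depend on $\beta$ or $\gamma$. By Assumption~\ref{ass},
\begin{equation}\label{eq:small}
 \frac{h(NT)}{W}\lesssim\beta\ell e^{\gamma\ell T}\Big(\frac{K^2\log N}{N}+\frac1K\Big)\to0 .
\end{equation}

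\textit{Step 1.} Let $\cB$ be the random set of times $t\in[0,NT]$ at which $c_2S_t>\cH(t)+\beta H$. By~\eqref{eq:liouville}, Lemma~\ref{lem:static} and Markov's inequality, $\P_0(t\in\cB)\le e^{-(\beta-C)H}$ for each $t$. Consider the grid consisting of $NT$ and the multiples of $N^{-5}$ in $[0,NT]$. It contains all integers in that interval. By a union bound and Fubini's theorem, with probability at least $1-e^{-\beta H/2}$, the bound~\eqref{eq:energy} holds, the set $\cB$ misses the grid, and $|\cB|\le N^{-5}$. We work on this event.

Suppose that $\cH(t)>h(t)$ for some $t$, and let $t_*$ be the infimum of such times. By right-continuity, $t_*>0$ and $\cH(t_*)\ge h(t_*)$. Let $t_1<t_*\le t_2$ be consecutive grid points. Then
\begin{equation}\label{eq:Sh}
 S_t\le2h(t)/c_2\qquad\text{for }t\in[0,t_1]\setminus\cB ,
\end{equation}
and these times are regular by~\eqref{eq:small}. In particular, $L_k\ge n_k\tau_k/2$ at all grid points up to $t_1$. Since~\eqref{eq:energy} gives $|\dot L_k|\lesssim\sqrt N$, the trajectory is admissible on $[0,t_2]$.

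\textit{Step 2.} We bound $\cH(t_1)$. As $\int_0^th\le Nh(t)/(\gamma\ell)$ and $n/W\lesssim\ell$, Proposition~\ref{prop:heat} and~\eqref{eq:Sh} yield
\[
 \eps\sum_k|Q_k(t)|\lesssim\Big(\eps+\frac{n}{W\gamma\ell}\Big)h(t)\lesssim\Big(\eps+\frac1\gamma\Big)h(t)\qquad\text{for }t\in[0,t_1]\setminus\cB .
\]
The coefficient of $\mathrm dQ_k$ in~\eqref{eq:balance} is $O(\eps)$, and its time derivative is $O(\eps/N)$. We integrate this term by parts, and on $\cB$ we use the crude bounds for $Q_k$ and $\mathcal R$. Proposition~\ref{prop:balance} then gives
\[
 \cH(t_1)\lesssim\Big(\eps+\frac1\gamma\Big)h(t_1)+\sqrt{Hh(t_1)}+\frac\ell N\int_0^{t_1}h+H
 \lesssim\Big(\eps+\frac1\gamma+\frac1{\sqrt\beta}\Big)h(t_1).
\]
Hence $\cH(t_1)\le h(t_1)/2$ if $\beta$, $\gamma$ and $N$ are large.

\textit{Step 3.} It remains to bound $V:=\sup_{t_1\le t\le t_2}|\cH(t)-\cH(t_1)|$, which is finite. Between collisions, $|\dot\cH|\lesssim N^2$ by \eqref{eq:dE} and~\eqref{eq:crude}. The function $\cH$ jumps only when a heavy particle $i_k$ receives a momentum $J$ from the left. The absolute value of that jump is
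\[
 J\,\Big|\frac{\hat v_{i_k}-u_k}{\theta_k}-\frac{\hat v_{i_k}-u_{k-1}}{\theta_{k-1}}\Big|\lesssim J\eps\sqrt{K\ell}=J\sqrt{\ell/K}.
\]
Now use~\eqref{eq:layer} with $w=1$, the bound $|G_1|\lesssim D_1$, and $t_2\notin\cB$. This gives
\[
 \sum_k\big(A_k^-(t_2)-A_k^-(t_1)\big)\lesssim S_{t_1}+S_{t_2}+1\lesssim h(t_1)+V .
\]
Thus $V\lesssim\sqrt{\ell/K}\,(h(t_1)+V)+1$, and so $V\le h(t_1)/4$ for large $N$. We conclude that $\cH(t_*)\le\frac34h(t_1)<h(t_*)$, which is a contradiction.
\end{proof}

We can now prove the main result.

\begin{theorem}[Hydrodynamic limit]\label{thm:main}
Let the masses satisfy Assumption~\ref{ass}. Let $(\tau,u,\theta)$ be a smooth solution of~\eqref{eq:euler} on $[0,T]\times\T$ with $\tau,\theta>0$, and let $Z(0)$ have law $\sG_0$. There is a constant $C$ such that the numbers $\omega_N>0$ given by
\[
 \omega_N^2:=e^{C\ell}\Big(\frac{K\log N}{N}+\frac1{K^2}\Big)+C|\bar m_N-\bar m|^2
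\]
tend to zero, and the following hold for all large $N$ and all $s\in[0,T]$.
\begin{enumerate}[label=(\roman*)]
\item Local equilibrium propagates: for every Borel set $A$,
\[
 \P(Z(Ns)\in A)\le e^{-N^{1/3}}+e^{N\omega_N^2}\,\sG_s(A)^{1/4}.
\]
\item For every $g\in C^1(\T)$ there is a constant $C_g$, independent of $N$ and $s$, such that
\[
 \Bigg|\frac1N\sum_{i=1}^Ng\Big(\frac iN\Big)
 \begin{pmatrix}r_i\\ m_iv_i\\ m_iv_i^2/2\end{pmatrix}(Ns)
 -\int_\T g(y)\begin{pmatrix}\tau\\ \bar mu\\ (\theta+\bar mu^2)/2\end{pmatrix}(s,y)\dd y\Bigg|\le C_g\,\omega_N
\]
with probability at least $1-2e^{-N^{1/3}}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $\omega_N\to0$ because $e^{C\ell}=K^{o(1)}$, $K\to\infty$ and $K\le N^{1/2}$. Proposition~\ref{prop:likelihood} and~\eqref{eq:liouville} give
\[
 \P_0(Z(Ns)\in A)\le e^{-\beta H/2}+\exp(\beta He^{\gamma\ell T})\,\psi_{Ns}(A).
\]
The parameters of $\psi_0$ and $\sG_0$ differ by $O(\eps)$. Those of $\psi_{Ns}$ and $\sG_s$ differ by $O(\eps+|\bar m_N-\bar m|)$. Since $\{Z(Ns)\in A\}$ is an event of the initial state, Lemma~\ref{lem:renyi} yields
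\[
 \P(Z(Ns)\in A)\le e^{CH}\,\P_0(Z(Ns)\in A)^{1/2},\qquad
 \psi_{Ns}(A)\le e^{CH+CN|\bar m_N-\bar m|^2}\sG_s(A)^{1/2}.
\]
Taking $\beta$ large and recalling that $\ell\ge1$ and $H\ge N^{1/3}$, we obtain~(i).

Under $\sG_s$ we can write $v_i=u+(\theta/m_i)^{1/2}\xi_i$, where the $\xi_i$ are independent standard Gaussians and $u,\theta$ are evaluated at $(s,i/N)$. Since $\sum_im_i\lesssim N$, Bernstein's bound shows that the empirical vector in~(ii) deviates from its $\sG_s$-mean by more than $x\in(0,1]$ with $\sG_s$-probability at most $Ce^{-cNx^2}$. Here the constants depend on $g$. By Assumption~\ref{ass}(iii) and summation by parts, that mean equals the integral in~(ii) up to $O(\eps+|\bar m_N-\bar m|)=O(\omega_N)$. We apply~(i) to the deviation event, with $x$ a large multiple of $\omega_N$. As $N\omega_N^2\ge N^{1/3}$, this proves~(ii).
\end{proof}

For the two applications, let $(b_i)_{i\ge1}$ be a bounded positive sequence such that $|\sum_{i\le l}(b_i-\bar b)|=O(l^{2/3})$ for some $\bar b>0$. Periodic sequences qualify, and so does almost every realization of a bounded i.i.d.\ sequence.

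\begin{corollary}
Let $n_*:=\lfloor N^{2/3}\rfloor$ and $m_i:=b_i+\alpha_Nn_*\one_{\{n_*\mid i\}}$ for $1\le i\le N$.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha_N=\alpha>0$ is constant, then Theorem~\ref{thm:main} holds with $\bar m=\bar b+\alpha$ and $\omega_N=O(N^{-1/3}\sqrt{\log N})$.
\item If $\alpha_N\to0$ and $\alpha_N\log N\to\infty$, then Theorem~\ref{thm:main} holds with $\bar m=\bar b$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take the multiples of $n_*$ as heavy particles. Their spacings on the ring lie in $[n_*,2n_*)$, and $K$ is of order $N^{1/3}$. Assumption~\ref{ass} holds with $\ell=\max(1,2/\alpha_N)$ and $\bar m_N=\bar b+\alpha_N$.
\end{proof}

\begin{corollary}\label{cor:fixed}
Let $\alpha>0$ and $N_j:=2^{\lceil(3/2)^j\rceil}$. Define, independently of $N$,
\[
 m_i:=b_i+\alpha\sum_{j\ge1}\frac{N_j}{j^2}\,\one_{\{N_j\mid i\}},\qquad i\ge1 .
\]
Then Theorem~\ref{thm:main} holds for the gas with masses $m_1,\dots,m_N$ and $\bar m=\bar b+\alpha\pi^2/6$, as $N\to\infty$ along the set
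\[
 \mathcal N:=\bigcup_{j\ge1}\{N: N_je^{j^3}\le N<N_{j+1}\}.
\]
This set has logarithmic density one.
\end{corollary}

\begin{proof}
Let $N_je^{j^3}\le N<N_{j+1}$, and take the multiples of $N_j$ as heavy particles. Their spacings lie in $[N_j,2N_j)$. Since $N_{j+1}\le2N_j^{3/2}$, we have $N^{2/3}\lesssim n$ and $K\lesssim N^{1/3}$. Assumption~\ref{ass}(i) holds with $\ell=\max(1,2j^2/\alpha)$, and $\log K\ge j^3-1$ gives $\ell=o(\log K)$.

Put $\bar m_N:=\bar b+\alpha\sum_{j'\le j}j'^{-2}$. Only the levels $j'\le j$ occur among the first $N$ masses. Hence the partial sums in~(iii) are bounded by a multiple of $N^{2/3}+\sum_{j'\le j}N_{j'}\lesssim n$.

For $j'\le j$, the number $N_{j'}$ divides $N_j$. Thus, for $l<N_j$, at most $l/N_{j'}$ of the $l$ indices on either side of a heavy particle are multiples of $N_{j'}$. This proves~(ii) for $l<N_j$. For larger $l$ it follows from~(iii).

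Finally, the sum of $1/N$ over all $N<N_{j+1}$ outside $\mathcal N$ is $O(j^4)=o(\log N_j)$.
\end{proof}

\begin{remark}
Some condition on the masses is necessary. If all masses are equal, collisions merely exchange velocities, and the gas follows free transport instead of~\eqref{eq:euler}. All results above apply unchanged to hard rods of positive length, with $r_i$ denoting the free gaps, since these obey the same dynamics.
\end{remark}

\end{document}
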